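\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}\def\cK{{\mathcal K}}\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}\def\cO{{\mathcal O}}\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}\def\cR{{\mathcal R}}\def\cU{{\mathcal U}}
\def\cX{{\mathcal X}}
\def\bA{{\mathbb A}}\def\bF{{\mathbb F}}\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}\def\bZ{{\mathbb Z}}\def\bk{\Bbbk}
\def\rH{{\mathrm H}}\def\rR{{\mathrm R}}
\def\Pic{\operatorname{Pic}}\def\td{\operatorname{td}}
\def\fr{{\mathrm{fr}}}

\title[Homological vanishing and rational points]{Homological vanishing\\ and density of rational points}
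\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Zariski density of rational points over $\bF_q(t)$, in large characteristic, for del Pezzo surfaces of every degree and for Fano threefolds of Picard rank one without cones of lines, provided there is one point. In Picard rank one, we obtain an asymptotic formula for the number of points of given height, and the lower bound predicted by Manin's conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F=\bF_q(t)$ be the function field of $B=\bP^1$ over a finite field of characteristic $p$, and $X$ a smooth Fano variety over $F$, with a smooth projective model
$$
\pi:\cX\to B.
$$
Rational points of $X$ are sections $\sigma$ of $\pi$, and their anticanonical height is $h(\sigma)=\deg\sigma^*T_{\cX/B}$. When $X(F)\neq\emptyset$, one expects:
\begin{itemize}
\item {\em Density}: $X(F)$ is Zariski dense.
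\item {\em Manin's conjecture} \cite{BM}: outside a thin set, the number of points of height at most $h$ has order $h^{\rho-1}q^h$, where $\rho$ is the rank of $\Pic(X)$.
\end{itemize}
The trace formula ties these questions to the cohomology of spaces of sections, in a range of degrees linear in $h$. This motivates the study of homological stability \cite{DT24}, \cite{DLTT25}. Tanimoto and Tschinkel \cite{TT25} formulated it for fibrations with jet conditions, proved it for projective, conic, and quadric surface bundles, and asked about del Pezzo surfaces. The approach has produced asymptotic formulas for quartic del Pezzo surfaces \cite{DLTT25}, \cite{FHL}, \cite{Tan26a}. It uses an explicit parametrization of sections. Where there is none, density itself is the problem:
\begin{itemize}
\item For del Pezzo surfaces of degree one, it is known in the presence of a conic bundle \cite{KM}, and under additional hypotheses in Picard rank one \cite{SvL}, \cite{DW}, \cite{CLOP}.
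\item For Fano threefolds in characteristic zero, density after a finite extension is known, except for sextic double solids \cite{HT}, \cite{BT}. Smooth examples of that type were found only recently \cite{CT}.
\end{itemize}
For del Pezzo surfaces over function fields, nearly sharp {\em upper} bounds are proved in \cite{Glas} and \cite{Tan26b}.

We consider varieties satisfying

\medskip
\noindent
{\bf Condition (L)}: $X$ is a smooth del Pezzo surface, or a smooth Fano threefold of geometric Picard rank one on which each geometric point lies on only finitely many rational curves of anticanonical degree one.
\medskip

The last requirement excludes only special threefolds with $(-K_X)^3\le4$, e.g., quartics and sextic double solids with an Eckardt point; see \cite[Section 4.2]{IP}. We say that $X$ has {\em complexity at most $R$} if it is defined in a projective space of dimension $\le R$ by equations of degree $\le R$, whose coefficients are polynomials in $t$ of degree $\le R$. Our main results are:

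\begin{theo}\label{thm:dense}
For every $R$ there is a $p_0$ with the following property. If $p\ge p_0$, and $X$ has complexity at most $R$, satisfies {\bf (L)}, and has an $F$-point, then $X(F)$ is Zariski dense.
\end{theo}

A del Pezzo surface of degree one always has a rational point, so that there the only hypothesis is that $p$ is large compared with the complexity.

\begin{theo}\label{thm:count}
Assume in addition that $\Pic(X)$ has rank one. Then there are a model $\cX$, a thin set $\mathfrak T\subset X(F)$, a nonzero quasi-polynomial $\lambda$, and a $\delta>0$ such that, for every dense open $U\subset X$,
$$
\#\{\sigma\in U(F)\setminus\mathfrak T\mid h(\sigma)=h\}=\lambda(h)\,q^h+O_U(q^{(1-\delta)h}).
$$
In particular, $U$ has $\gg q^h$ rational points of height at most $h$, as $h\to\infty$.
\end{theo}

Manin's conjecture predicts that $\lambda$ has degree zero and specifies its mean value. We do not prove this, nor weak approximation, and $p_0$ is not explicit.

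The role of homological stability is played by a vanishing theorem, which needs no stabilization maps. We add to the space of sections the divisor of combs with free teeth. Theorem~\ref{thm:vanish} says that the cohomology relative to this divisor vanishes in a range linear in $h$, uniformly in jet conditions. In degree zero, this is a form of the movable bend-and-break of \cite{LT24}. The trace formula turns it into an approximate linear recurrence for the number of points of height $h$. Its initial values are controlled by the Lang--Weil estimates.

We use combs as in \cite{GHS} and \cite{KS}, Drinfeld's local model of arc spaces \cite{Dri}, and the method of Wan and Zhang for bounding Betti numbers \cite{WZ}; see \cite{FHL} for such bounds on spaces of curves. Section~\ref{sect:dim} gives approximate versions, in large characteristic, of results of Lehmann, Riedl, and Tanimoto \cite{LRT}. For surfaces, compare \cite{Tan26b}.

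\section{Generalities}\label{sect:gen}

\subsection*{Notation}

Put $n=\dim X$, $H=-K_X$, and $\bk=\overline{\bF}_q$. Degrees of curves in $X$, or in smooth fibers of $\pi$, refer to $H$. {\em Lines} and {\em conics} are rational curves of degree $1$ and $2$. Sections may be defined over any algebraically closed extension of $\bk$, and $\td$ is the transcendence degree of a field of definition.

A section is {\em $r$-free} if $\rH^1(B,\sigma^*T_{\cX/B}(-\lceil r\rceil))=0$. For $r\ge0$, the space of sections is then smooth at $\sigma$, of dimension $h(\sigma)+n$, and restriction to a subscheme of $B$ of length $\le r$ is a smooth map there. As in \cite{TT25}, $\Sigma$ denotes a finite set of jets of local sections in distinct fibers; $\deg\Sigma$ is its total length and $|\Sigma|\subset B$ its support.

In characteristic zero, the Fujita invariant $a(Y,L)$ is the least $a\ge0$ such that $K+aL$ is pseudo-effective on a resolution of $Y$. If $Y_0$ is smooth, $L$ is ample, and $a(Y_0,L)\le1$, then the subvarieties with $a(Y,L)>1$ lie in a proper closed subset. For uniruled $Y_0$ this is \cite[Theorem 1.1]{HJ}; otherwise, use that such $Y$ are covered by rational curves of bounded degree.

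Cohomology is geometric, with coefficients in $\Lambda=\overline{\bQ}_2$, unless indicated.

\subsection*{Bounded families}

Varieties of complexity at most $R$ are parametrized by a scheme of finite type over $\bZ$. By Noetherian induction, it suffices to prove the theorems at the $\bF_q$-points of a dense open subset of an integral subscheme $S$ dominating $\operatorname{Spec}\bZ$. Failure of {\bf (L)} at the generic point spreads to an open subset, so we assume that {\bf (L)} holds there.

Let $K$ be the function field of $S$. We make finitely many constructions over $\overline K$, in characteristic zero, spread them out, and use the same letters for their reductions. The phrase ``for large $p$'' allows us to shrink $S$. Constants, often denoted by $C$, do not depend on $q$ or on the point of $S$.

Fix a smooth model $\cX\subset B\times\bP^N$ over $K$, with $N>n$, such that $\cO_{\bP^N}(1)$ is ample on $\cX$ and restricts to $m_0H$ on $X$. A section of height $h$ has degree $e=m_0h+O(1)$ in $\bP^N$. Let $B^\circ\subset\bA^1$ be a dense open subset over which the fibers are smooth Fano varieties and our constructions extend.

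The {\em class} of a curve is the linear form it defines on $\Pic(\cX_{\overline K})$. If $n=2$, extend each of the finitely many conic bundle classes on $X_{\overline K(t)}$ to a divisor $\mathsf f$ on $\cX$. A class $\alpha$ is {\em central} if
$$
\mathsf f\cdot\alpha\ge h(\alpha)/5\quad\text{for all }\mathsf f;
$$
for $n=3$ there is no condition. Suppose that $\Pic(X)$ has rank one. Then the sum over the Frobenius orbit of $\mathsf f$ is a multiple of $H$, up to vertical divisors. A Frobenius-invariant class $\alpha$ of a section, possibly with curves in smooth fibers added, thus satisfies $\mathsf f\cdot\alpha=2h(\alpha)/H^2+O(1)$. It is central once its height is large.

\subsection*{Curves and subvarieties}

The next three lemmas are in characteristic zero. They involve a proper closed subset $V\subset X$, defined over $K(t)$, which we enlarge as needed.

\begin{lemm}\label{lemm:chains}
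We can choose $V$ so that:
\begin{enumerate}
\item Rational curves of degree $\le n+1$ not contained in $V$ are free. In particular, $V$ contains all lines.
\item For $x\notin V$ and $c\le n+1$, the reducible stable curves of genus zero and degree $c$ through $x$ sweep out a set of dimension $\le c-2$.
\item For every $y\in X$ and $c\geq 1$, the points $x\notin V$ joined to $y$ by a stable curve of genus zero and degree $c$ form a set of dimension $\le\min(c-1,n)$.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), see \cite[II.3.10]{Kol}. Free curves of degree $c$ through any given point depend on $c-2$ parameters, and each point lies on finitely many lines. This gives (3), where only $c\le3$ matters, and (2) for $c\le3$. A reducible quartic through two general points of a threefold would consist of two general conics that meet. This is impossible, since a general free curve avoids a given subset of codimension two \cite[II.3.7]{Kol}.
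\end{proof}

Call a surface $Y$ in a threefold $X$ {\em rigid} if $K+H$ has Iitaka dimension zero on a resolution of $Y$.

\begin{lemm}\label{lemm:sub}
We can choose $V$ so that the following holds for proper subvarieties $Y$ of the geometric generic fiber.
\begin{enumerate}
\item If $a(Y,H)>3/2$, then $a(Y,H)=2$, and $Y$ is a line or a surface fibered in lines by $K+2H$.
\item If $Y\not\subset V$ and $a(Y,H)>3/4$, then $a(Y,H)=1$, and $Y$ is a conic, a surface fibered in conics by $K+H$, or a rigid surface.
\item The conics and rigid surfaces not contained in $V$ belong to finitely many families with generically finite, dominant evaluation maps. Such a map is birational only if $n=2$ and the family is a conic bundle.
\end{enumerate}
\end{lemm}

\begin{proof}
By the minimal model program, a nonzero Fujita invariant $a$ of a curve or surface has the form $2/j$ or $3/j$. On a surface, $K+aH$ either defines a fibration in rational curves of degree $2/a$, or has Iitaka dimension zero. In the latter case, for $a=3,2,1$, the normalization of $(Y,H)$ is a plane, a quadric, or an anticanonical del Pezzo surface, respectively.

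If $n=3$ and $H^2\cdot Y\le2$, then $X$ is a sextic double solid and $Y\in|H|$. Plane sections of a smooth surface are reduced, so that
\begin{equation}\label{eqn:deg2}
H^2\cdot Y\le2\quad\Longrightarrow\quad H^2\cdot Y=2,\ \ Y\text{ is normal},\ \ K_Y=0.
\end{equation}
This proves (1). We get (2) by including in $V$ all subvarieties with $a>1$.

Rigid surfaces have degree at most $9$, so they form finitely many families; we include the nondominant ones in $V$. The tangent space of a family at a general member injects into $\rH^0(K+H)$, so each family has dimension at most one. Finitely many conics pass through a general point.

Finally, suppose that an evaluation map is birational. Its ramification divisor restricts to $K+H$ on a general member. It is therefore disjoint from a general conic, respectively, from a general curve in a multiple of $|H|$ on a general rigid surface. This curve is disjoint from a nonzero effective divisor on $X$, swept out by other members. This is impossible in Picard rank one, and gives a conic bundle on a surface.
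\end{proof}

\subsection*{Exceptional sections}

Let $\cR_c$ be the variety of free maps $\bP^1\to\cX_b$ of degree $c$, with $b\in B^\circ$. Evaluation at $\infty$ makes it smooth over $\cX$, of relative dimension $c$. Put $\cR=\bigsqcup_{c=2}^{n+1}\cR_c$. Fix a finite extension $\mathbb L$ of $\overline K(\cX)$, Galois over $K(\cX)$, which contains
\begin{itemize}
\item the function fields of the total spaces in Lemma~\ref{lemm:sub}(3),
\item the algebraic closure of $\overline K(\cX)$ in the function field of each component of $\cR$.
\end{itemize}
Let $X_i\to X$ be smooth projective models of the intermediate fields of degree $\ge2$ that are geometrically integral over $\overline K(t)$.

\begin{lemm}\label{lemm:cover}
We can choose $X_i$ with a nonconstant morphism $\iota:X_i\to\bP^1$, an ample $\bQ$-divisor $L_i$, and a $\gamma_0>0$, such that
$$
K_{X_i}+L_i\quad\text{and}\quad H-L_i-\gamma_0\,\iota^*\cO(1)
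$$
are $\bQ$-effective.
\end{lemm}

\begin{proof}
For a generically finite cover of degree $\ge2$ of a smooth del Pezzo surface or Fano threefold, the ramification divisor $K_{X_i}+H$ has positive Iitaka dimension; see \cite[Theorem 6.2]{LT17} and \cite[Theorem 5.5]{BLRT}. Let $\iota$ be given by a pencil in a multiple of it. Construct $X_i$ from the normalization of $X$ by blowups over subsets of codimension $\ge2$. There is then an effective exceptional divisor $E$ with $-E$ relatively ample. It is supported in the ramification divisor, since $X$ is smooth. Take $L_i=H-\gamma_1E-\gamma_0\iota^*\cO(1)$, with $0<\gamma_0\ll\gamma_1\ll1$.
\end{proof}

We include in $V$ the images of these effective divisors and of all subvarieties of $X_i$ with $a(\cdot,L_i)>1$. We also assume that, outside $V$, the covers are finite \'etale, and that each component of $\cR$ has nonempty, geometrically irreducible fibers over the corresponding cover.

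\begin{defi}
A section is {\em exceptional} if it lies in $V$ or lifts to some $X_i$, over an algebraically closed field of constants.
\end{defi}

For a nonexceptional $\sigma$, the pullback of the Galois cover is connected. Thus
\begin{equation}\label{eqn:comp}
\text{the geometric components of $\sigma^*\cR$ correspond to those of $\cR$.}
\end{equation}
The exceptional $F$-points form a thin set $\mathfrak T$. Indeed, outside $V$, their decomposition groups are proper subgroups of bounded index in $\operatorname{Gal}(\mathbb L/F(X))$. This group is an extension of $\widehat{\bZ}$ by a finite group, and has finitely many such subgroups.

\subsection*{Equations}

A section of degree $e$ is given by a tuple $\varphi=(\varphi_0,\dots,\varphi_N)$ of coprime binary forms. The equations of $X$ impose $O(e)$ equations of bounded degree on its $O(e)$ coefficients.

Choose integral primitive elements of the nontrivial intermediate fields of $\mathbb L$, and multiply their minimal polynomials and the conjugates of these. This gives a weighted homogeneous polynomial $\Phi(z;t,y)$ over $K$, monic in $z$, whose discriminant we include in $V$. A section not in $V$ is exceptional if and only if $\Phi(z;t,\varphi)$ has a root $z$ which is a polynomial in $t$, necessarily of degree $O(e)$. The scheme of pairs $(\varphi,z)$ is finite over the space of tuples, with fibers of bounded cardinality. In particular, being exceptional is a closed condition.

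A section fails to be $r$-free, for an integer $r=O(e)$, if and only if $\sigma^*\Omega_{\cX/B}(r-2)$ has a nonzero section. On the smooth locus of $\pi$, write $\Omega_{\cX/B}$ as the kernel of a fixed map between sums of line bundles. The condition then becomes the solvability of $O(e)$ equations of bounded degree in $O(e)$ further variables. By B\'ezout's theorem, the sum of the degrees of the components is at most $C^e$, both for the space of sections and for the locus of those that are not $r$-free. Recall that a projective variety of dimension $m$ and degree $d$ has at most $2dq^m$ points over $\bF_q$.

\section{Dimensions of spaces of sections}\label{sect:dim}

\subsection*{Sweeping out subvarieties}

Fix a projective variety $Y_0$ of dimension $\le n$ over $\overline K(t)$, with an embedding and finitely many ample $\bQ$-divisors $L$; let $h_L$ be the associated heights. Geometrically integral subvarieties of bounded degree are parametrized by a scheme of finite type. We stratify it in characteristic zero, so that our constructions on the generic member of a stratum extend to all its members, and spread out. For $Y$ in characteristic $p$, we write $a(Y,L)$ for the invariant of the generic member of its stratum.

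\begin{lemm}\label{lemm:sweep}
For every $\epsilon>0$ there is an $\eta>0$ such that the following holds for any fixed $C$ and large $p$ and $e$. Let $Z$ be an irreducible variety of degree $\le C^e$ parametrizing points of $Y_0$ given by coprime forms of degree $e$, and let $\sigma$ be its generic member. Then $\sigma$ is the generic point of a geometrically integral $Y\subset Y_0$ of degree $O_\epsilon(1)$, defined over $\Omega(t)$ for some algebraically closed $\Omega$, and
$$
\dim Z\le a(Y,L)\,h_L(\sigma)+\epsilon e\quad\text{for all }L.
$$
If $Y=Y_0=X$, then $\sigma$ is $\eta e$-free.
\end{lemm}

\begin{proof}
{\em Step 1.}
Take $b_1,b_2,\ldots$ algebraically independent over $\bk(\sigma)$. Let $\Omega_j$ be the algebraic closure of $\bk(b_i,\sigma(b_i):i\le j)$. Let $Z_j$ be the locus of $\sigma$ over $\Omega_j$, and $Y_j$ the locus of the point $\sigma(t)$ over $\Omega_j(t)$. Then $Z_{j+1}$ is a component of a linear section of $Z_j$, of codimension $\dim Y_j$. In particular, $\deg Z_j\le C^e$.

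The $Y_j$ are geometrically integral and decreasing. With $r=\lfloor\epsilon e/2n^2\rfloor$, there is a $j\le nr$ such that $Y_j=Y_{j+r}$. Put $Y=Y_j$, $\Omega=\Omega_j$, and $d=\dim Y$. We have
$$
\dim Z\le\dim Z_j+\epsilon e/2,
$$
and may assume $d>0$. The $\sigma(b_i)$, for $j<i\le j+r$, are independent generic points of the fibers $Y_{b_i}$.

\medskip\noindent
{\em Step 2.}
We bound $\deg Y$ by the determinant method \cite{HB}, \cite{Sal}. Let $M$ be the Hilbert function of $Y$ in a large degree $l$. Evaluating $M$ independent monomials at $M$ general members of $Z_{j+r}$ gives a nonzero determinant, of degree at most $Mle$ in $t$. These members pass through the same smooth point of $Y_{b_i}$. Expanding in local coordinates shows that the determinant vanishes at $b_i$ to order at least
$$
\Big(\frac d{d+1}+o(1)\Big)\,Ml\,(\deg Y)^{1/d},\qquad l\to\infty.
$$
Hence $\deg Y\le(2e/r)^d$. Interpolation through boundedly many members then shows that the Hilbert point of $Y$ has height $O_\epsilon(e)$.

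\medskip\noindent
{\em Step 3.}
Choose $d$ independent affine coordinates of each $\sigma(b_i)$, for $j<i\le j+r$. Complete them, by ratios of coefficients of $\sigma$, to a transcendence basis of the function field of $Z_j$, with the $b_i$ adjoined to the constants. By B\'ezout's theorem, the resulting finite extension has degree at most $C^e$. Its module of differentials has dimension at most $e\log_pC<r/2$. Thus the map
$$
T_\sigma Z_j\to\bigoplus_{j<i\le j+r}T_{\sigma(b_i)}Y_{b_i}
$$
has corank less than $r/2$.

It follows that the subsheaf $\cN$ generated by $T_\sigma Z_j$, in the pullback of the tangent bundle of the ambient projective space, has rank $d$. As $\cN$ is globally generated,
$$
\dim Z_j\le\deg\cN+d.
$$
If $Y=X$, the bound on the corank also shows that each summand of $\sigma^*T_{\cX/B}$ has degree greater than $r/2-1$. This gives the last assertion.

\medskip\noindent
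{\em Step 4.}
Consider the stratum containing $Y$, as a variety over $\overline K$ dominating $B$. By \cite[Theorem 0.3]{AK}, after compactification, alteration of the base, and modification, its universal family becomes a weakly semistable morphism $\cU\to W$. This means that $W$ is smooth and projective, and that the map is flat and toroidal, with reduced fibers and no horizontal boundary. Then $\omega_{\cU/W}$ is the determinant of the relative logarithmic cotangent bundle. We arrange that $L$ is semiample on $\cU$.

Let $a>a(Y,L)$ be rational and $A$ ample on $W$. Direct images of divisible multiples of $K_{\cU/W}+aL$ are nonzero, and weakly positive by \cite[Theorem 1.1]{Fuj}. Since the map is equidimensional, $K_{\cU/W}+aL+\epsilon'A$ is $\bQ$-effective for every rational $\epsilon'>0$. Fix $a$ close to $a(Y,L)$, a small $\epsilon'$, and such an effective divisor. Shrink the stratum so that the alteration is finite \'etale, the fibers of $\cU$ are birational to the members, and no fiber lies in this divisor. The complement is treated by Noetherian induction.

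The Hilbert point of $Y$ lifts to a map $w:B'\to W$, for a separable cover $B'\to B$ defined over $\Omega$, and $\sigma$ lifts to $\sigma':B'\to\cU$. A local equation of the boundary pulls back to a unit times a power of a uniformizer of $B'$ defined over $\Omega$. Hence derivations of $\Omega(\sigma)/\Omega$ give regular sections of the pullback of the relative logarithmic tangent bundle. They generate the pullback of $\cN$, which has full rank. Therefore
$$
[B':B]\deg\cN\le-K_{\cU/W}\cdot\sigma'\le aL\cdot\sigma'+\epsilon'A\cdot w.
$$
Since $A\cdot w=O_\epsilon(e)$, the lemma follows.
\end{proof}

\subsection*{Dimension estimates}

We say that $\sigma$ {\em lies on a subvariety with $w$ parameters} if the subvariety is defined over $\Omega(t)$, with $\td\Omega\le w$. If it has dimension $d$, then the values of $\sigma$ at any $r$ points of $B$ generate a field of transcendence degree at most $w+dr$ over the field of definition of these points.

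\begin{prop}\label{prop:dim}
There are $\gamma,\eta\in(0,1)$ such that, for every $\epsilon>0$ and large $p$, the following holds for all sections $\sigma$, with $h=h(\sigma)$.
\begin{enumerate}
\item If $\sigma\not\subset V$, then $\td\sigma\le(1+\epsilon)h+O_\epsilon(1)$.
\item If $\sigma\not\subset V$ is exceptional, then it lies on a proper subvariety with $w$ parameters, where $\td\sigma\le(1+\epsilon)h-\gamma w+O_\epsilon(1)$.
\item If $\sigma$ is neither exceptional nor $\eta h$-free, and $\mathsf f\cdot\sigma\ge h/6$ for all $\mathsf f$, then $\td\sigma\le(1-\gamma)h+O(1)$.
\item Either $\td\sigma\le(3/2+\epsilon)h+O_\epsilon(1)$, or $\sigma$ lies on a curve with $w$ parameters, where $\td\sigma\le(2+\epsilon)h-w/2+O_\epsilon(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Apply Lemma~\ref{lemm:sweep} to a component containing $\sigma$. Since $Y\not\subset V$, we have $a(Y,H)\le1$.

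(2) Let $\sigma'$ be a lift to $X_i$, and $u$ the degree of the rational function $\iota(\sigma')$. By Lemma~\ref{lemm:cover}, $h_{L_i}(\sigma')\le h-\gamma_0u+O(1)$. As in (1), $\td\sigma'\le(1+\epsilon)h_{L_i}(\sigma')+O_\epsilon(1)$. The image of the fiber of $\iota$ through $\sigma'$ has $2u+1$ parameters.

(3) Apply Lemma~\ref{lemm:sweep}, with a fixed small $\epsilon_0$, to a component through $\sigma$ of the locus of sections that are not $\eta h$-free. Its generic member is nonexceptional. For small $\eta$ we have $Y\ne X$, and we are done if $a(Y,H)\le3/4$. Otherwise, the generic member lifts to one of the families in Lemma~\ref{lemm:sub}(3), which must be birational to $X$. Thus $Y$ is a fiber of a conic bundle $\mathsf f$. Now use the ample divisor $L=H-\gamma_2\mathsf f$, for a fixed small $\gamma_2\gg\epsilon_0$. We have $a(Y,L)=1$ and $h_L\le(1-\gamma_2/6)h+O(1)$.

(4) By Lemmas~\ref{lemm:sub}(1) and \ref{lemm:sweep}, we always have $\td\sigma\le(2+\epsilon/2)h+O_\epsilon(1)$. If the first alternative fails, then the generic member of a component through $\sigma$ lifts to the universal family of lines. By properness, so does $\sigma$. For an isolated line take $w=0$; this covers $n=2$.

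Otherwise, $\sigma$ lifts to the $\bP^1$-bundle $\cP$ over a normalized curve of lines, and $\cP$ is finite over $X$, by {\bf (L)}. If this curve has positive genus, Lemma~\ref{lemm:sweep} applied to it shows that the line has $\epsilon h+O_\epsilon(1)$ parameters. If it has genus zero, then $\cP=\bP(\cO(a_1)\oplus\cO(a_2))$ over $\bP^1_{\overline K(t)}$, with tautological class $H$. By \eqref{eqn:deg2}, $a_1+a_2\ge3$. If the line is given by a rational function of degree $u$, the two fiber coordinates of $\sigma$ are polynomials of degrees at most $h-a_iu+O(1)$. If one of them is zero, $\sigma$ lies on a fixed curve. If not, $\td\sigma\le2h-u+O(1)$, and we take $w=2u+1$.
\end{proof}

Every component of the space of sections has dimension at least $h+n$. By (3), nonexceptional sections of a central class of large height thus form a variety of pure dimension $h+n$.

\section{Combs and quasi-sections}

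\subsection*{Combs}

A {\em tooth} is a free rational curve of degree at most $n+1$ in a fiber over $B^\circ\setminus|\Sigma|$. A {\em comb} is a stable map consisting of a section matching $\Sigma$, the {\em handle}, and of teeth attached at distinct points. Let $\cC(\alpha,\Sigma)$ be the stack of combs of class $\alpha$ with nonexceptional handle. Put $h=h(\alpha)$, and let
$$
\cC^\fr(\alpha,\Sigma)\subset\cC(\alpha,\Sigma)
$$
be the open substack where the handle is $(\eta h/2)$-free. For $\deg\Sigma\le\eta h/4$, it is a smooth Deligne--Mumford stack of dimension
$$
m=h+n-n\deg\Sigma.
$$
Combs with at least one tooth form a normal crossings divisor, the {\em boundary}. We write $\jmath$ for the inclusion of its complement, here and in the variants below.

Given distinct $b_1,\dots,b_k\in B^\circ\setminus|\Sigma|$, a {\em pointed comb} is a comb with a point of its domain, possibly a node, over each $b_j$. The stack $\cC^+$ of pointed combs in $\cC^\fr(\alpha,\Sigma)$ is obtained by blowing up the loci, of codimension two, where there is a tooth over $b_j$. It is again smooth, with normal crossings boundary, and has the same cohomology with coefficients in $\jmath_!\Lambda$.

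\subsection*{Quasi-sections}

Let $Q$ be the projective scheme of nonzero tuples $\varphi$ of binary forms of degree $e$, up to scaling, that satisfy the equations of $X$. We write $\varphi=D\sigma$, where $D$ is the divisor of base points and $\sigma$ is a section. A stable map to $B\times\bP^N$ of degree $(1,e)$ {\em contracts} to a tuple: each vertical tree is replaced by a base point, with multiplicity the degree of the tree in $\bP^N$. Contraction is a morphism \cite{Giv}. Pointed combs map to
$$
Q^+=\Big\{(\varphi,x)\in Q\times\prod_j\cX_{b_j}\ \Big|\ \varphi(b_j)\text{ lies on the line }x_j,\text{ for all }j\Big\}.
$$

The following factorization is modeled on \cite{Dri}.

\begin{lemm}\label{lemm:local}
There is a constant $C_1$ with the following property. Let $z=(D\sigma,x)\in Q^+$ be a closed point such that $\sigma$ is $C_1(\deg D+\deg\Sigma)$-free. Then there are schemes $\cL_b$ and stacks $\cC_b\to\cL_b$, for $b\in|D|\cup|\Sigma|$, and smooth morphisms
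$$
Q^+\longleftarrow U\longrightarrow\prod_b\cL_b,
$$
the first having $z$ in its image, such that the stack of all pointed combs and $\prod_b\cC_b$ have isomorphic reduced pullbacks to $U$. Base points and teeth near $b$ are determined by the factor indexed by $b$.
\end{lemm}

\begin{proof}
{\em Step 1.}
Choose $t$ so that all these points $b$ are finite. The morphism $\pi$ is smooth along $\sigma$. After a linear change of coordinates, there are $N-n$ equations $f=(f_i)$ of $\cX$, homogeneous of bounded degrees $\ge2$, whose Jacobian matrix in the last $N-n$ variables is invertible at every $\sigma(b)$. Multiply $f_1$ by the polynomial in $t$ defining the sum of the reduced divisor $|D|$ and the divisor of $\Sigma$. Let $J$ be the resulting Jacobian, $J^\#$ its adjugate, and $\Delta=\det J$.

\'Etale locally on the cone over $Q$, Hensel's lemma gives a monic factor $g=\prod_bg_b$ of $\Delta(\varphi)$, collecting the roots near the points $b$. Its degree is $\nu=O(\deg D+\deg\Sigma)$. Let $\cL$ be the scheme of pairs $(g,\psi)$, with $g$ monic of degree $\nu$ and $\psi$ a tuple of polynomials modulo $g^3$, such that
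$$
\Delta(\psi)\equiv g\cdot(\text{unit}),\qquad J^\#(\psi)f(\psi)\equiv0\pmod{g^3}.
$$
By the Chinese remainder theorem, $\cL$ is \'etale locally a product of such schemes $\cL_b$. Let $U$ be the space of triples $(\varphi,u,w)$, where $u$ is a unit modulo $g^3$ and $w$ is a vector modulo $g$, supported in the last $N-n$ coordinates. We claim that the map
$$
U\to\cL,\qquad(\varphi,u,w)\mapsto(g,\ u\varphi+g^2w)
$$
is smooth at $(D\sigma,1,0)$.

\medskip\noindent
{\em Step 2.}
Take a small extension $A'\to A$ of Artin rings, a point of $U(A)$, and a lift $(g,\psi)\in\cL(A')$ of its image. Lift $\psi$ to the $g$-adic completion, compatibly with $u\varphi+g^2w$. After multiplication by $J^\#(\psi)/g^3$, the equation $f(\psi-g^2w')=0$ reads
$$
(\text{unit})\cdot w'=(\text{constant})+g\cdot(\text{polynomial in }w').
$$
It has a unique solution, which reduces to $w$. Dividing $\psi-g^2w'$ by a lift of $u$, we obtain a formal lift of $\varphi$ near the roots of $g$. It satisfies all equations of $X$, since $f$ defines $X$ near $\sigma$. Elsewhere, lifts of $\varphi$ exist locally, by smoothness.

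We need a global lift that agrees with the formal one modulo $g^3$, up to a change of $u$. Let $\cE\subset\cO(e)^{N+1}$ be the subbundle of vectors tangent to the cone over the fibers, along $\sigma$. The obstruction lies in $\rH^1$ of the subsheaf of $\cE$ which equals $\cO\varphi+g^3\cE$ near the roots of $g$, and $\cE$ elsewhere. This sheaf is an extension of $\sigma^*T_{\cX/B}(\deg D-3\nu)$ by a line bundle containing $\cO\varphi$. Its $\rH^1$ vanishes when $\sigma$ is $3\nu$-free. This proves the claim.

If $b=b_j$, add $x_j$ to the data in $U$ and $\cL_b$; the incidence condition depends only on $\psi(b_j)$. The other $x_j$ are determined by $\varphi$.

\medskip\noindent
{\em Step 3.}
Shrinking $\cL_b$, lift $\psi$ modulo $g_b^3$ to a tuple $\psi_b$ of polynomials with no base points other than roots of $g_b$. Let $\cG_b\to\cL_b$ be the stack of stable maps to $B\times\bP^N$ contracting to $\psi_b$. Near its roots, $g$ lies in the ideal generated by the $\varphi_i$, since $\Delta(\varphi)$ does. Hence $\psi_b=M\varphi$ there, for a matrix $M\equiv u\pmod g$.

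This matrix is a family of automorphisms of $\bP^N$, trivial modulo $g$. Consequently, over $U$, a stable map contracting to $\varphi$ is the same as a collection of objects of the $\cG_b$, with the same vertical components and the same jets along $\Sigma$. Each condition defining pointed combs refers to a single $b$. These conditions define the $\cC_b$; they are locally closed, as one checks on $U$.
\end{proof}

\section{Homological vanishing}

\begin{theo}\label{thm:vanish}
There is a $\delta>0$ such that the following holds for large $p$. If $\alpha$ is a central class of large height $h$, and $\deg\Sigma\le\delta h$, then
$$
\rH^i(\cC^\fr(\alpha,\Sigma),\jmath_!\Lambda)=0\quad\text{for }i\le\delta h.
$$
\end{theo}

\begin{proof}
Fix a small $\tau>0$, and let $T=8\lceil\tau h\rceil$. We assume $\deg\Sigma\le T$ and use Proposition~\ref{prop:dim} with $\epsilon\le\tau$. The constants in $O(T)$ will not depend on $\tau$ or $\epsilon$. We prove vanishing for $i<T/24$.

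\medskip\noindent
{\em Step 1.}
Choose $k$ divisible by $\lceil4/\eta\rceil$, with
$$
m-nk=3T+O(1).
$$
Take $b_1,\dots,b_k$ algebraically independent over $\bk$, and divide them into $\lceil4/\eta\rceil$ {\em blocks}, each of size $k'\le\eta h/4$. We work over the algebraic closure of $\bk(b_1,\dots,b_k)$, and take $\td$ over this field. Let
$$
\mu:\cC^+\to\cQ\subset Q^+
$$
be the contraction, where $\cQ$ is the closure of the image. It has pure dimension $m$. On combs with $l$ teeth, the fibers of $\mu$ have dimension at most $2l$.

Call $z=(D\sigma,x)\in\cQ$ {\em bad} if $\sigma$ is exceptional, or is not $(\eta h/2)$-free, or if $\deg D>\eta h/4C_1$. Lemma~\ref{lemm:local} applies at all other closed points.

\medskip\noindent
{\em Step 2.}
We claim that if $z$ is bad and $\td z\ge m-2T$, then, for some block $I$,
\begin{equation}\label{eqn:block}
\td(x_j)_{j\in I}\le nk'-T.
\end{equation}
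Suppose not. Then $x_j\notin V$ for all but $O(T)$ indices. Put $h'=h(\sigma)$ and $c_b=\operatorname{mult}_b(D)/m_0$, so that
$$
\sum_bc_b=h-h'+O(1).
$$
By stable reduction, $z$ comes from a pointed stable map of class $\alpha$. For $b\in|D|\cap B^\circ$, its part over $b$ is a curve of degree $c_b$ through $\sigma(b)$, which contains $x_j$ if $b=b_j$. Given $\sigma$, the remaining parameters of $z$ are bounded by Lemma~\ref{lemm:chains}:
\begin{itemize}
\item The $x_j\in V$ contribute $O(T)$.
\item A point $b_j\in|D|$ with $x_j\notin V$ has $c_{b_j}\ge2$, and contributes at most $\min(c_{b_j}-1,n)$.
\item Any other $b\in|D|$ contributes at most its position. It contributes nothing if $b\notin B^\circ$, or if $c_b=1$ and $\sigma\not\subset V$, since then $\sigma(b)\in V$.
\end{itemize}

Assume that $\sigma\not\subset V$. Each contribution of the last two kinds is at most $3c_b/4$. Thus
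$$
h-O(T)\le\td\sigma+\tfrac34(h-h').
$$
By Proposition~\ref{prop:dim}(1), $\deg D=O(T)$ and $\td\sigma\ge h-O(T)$. If $\sigma$ is exceptional, then by (2) it lies on a proper subvariety with $O(T)$ parameters. The left side of \eqref{eqn:block} is then at most $(n-1)k'+O(T)$, a contradiction. If it is not, then (3) applies, as $\alpha$ is central and $\deg D=O(T)$. It shows that $\sigma$ is $\eta h'$-free, so that $z$ is not bad.

Assume that $\sigma\subset V$. Then $b_j\in|D|$ whenever $x_j\notin V$, and we obtain
$$
\td\sigma\ge h'+k-O(T),\qquad h'\le h-2k+O(T)\le k+O(T).
$$
This excludes the first alternative of Proposition~\ref{prop:dim}(4). The second shows that $h'\ge k-O(T)$, and that $\sigma$ lies on a curve with $O(T)$ parameters. For each block,
$$
nk'-T\le k'+\sum_{j\in I}(c_{b_j}-1)+O(T).
$$
Summing over the blocks gives $\sum_jc_{b_j}\ge nk-O(T)$. Hence $h'=O(T)$, a contradiction.

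\medskip\noindent
{\em Step 3.}
Let $\cB\subset\cQ$ be the closure of the set of points that are bad, or over which $\mu$ has a fiber of dimension greater than $T$. Such a fiber involves more than $T/2$ teeth, so points of the second kind form a set of dimension at most $m-3T/2$.

Put $s=T/4$, and let $b_1,\dots,b_s$ lie in one block. Define an open subset $\Theta\subset\prod_j\cX_{b_j}$ by removing
\begin{itemize}
\item for each component of $\cB$ of dimension greater than $m-3T/2$, the preimage of the closure of its projection to a block satisfying \eqref{eqn:block},
\item the locus where at least half of $x_1,\dots,x_s$ lie in $V$.
\end{itemize}
With subscripts denoting restriction to $\Theta$, we have $\dim\cB_\Theta\le m-3T/2$. Put
$$
\cC'=\mu^{-1}(\cQ_\Theta\setminus\cB).
$$

Each removed subset has codimension at least $T/8$ in a single block, and evaluation of handles on a block is smooth. Combs with $l$ teeth have codimension at least $l$ in $\cC^+$, and at most $l$ of their points are off the handle. Those which do not map to $\Theta$ thus have codimension at least $l+\max(0,T/8-3l)$. Those which map to $\cB_\Theta$ have codimension at least $\max(l,3T/2-2l)$. Hence $\cC^+\setminus\cC'$ has codimension at least $T/24$. Since $\jmath_!\Lambda[m]$ is perverse, the restriction
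$$
\rH^i(\cC^+,\jmath_!\Lambda)\to\rH^i(\cC',\jmath_!\Lambda)=\rH^i(\cQ_\Theta,\cK),\qquad\cK:=\rR(\mu|_{\cC'})_*\jmath_!\Lambda,
$$
is injective for $i<T/24$.

\medskip\noindent
{\em Step 4.}
Let $W\subset\cQ_\Theta$ be defined by $\varphi(b_1)=\dots=\varphi(b_s)=0$. Since $\varphi(b_j)$ lies on the line $x_j$, each condition is a single equation, and its complement is affine over $\Theta$. We use the estimates on perverse amplitude in \cite[4.1, 4.2.4]{BBD}.

The fibers of $\mu|_{\cC'}$ have dimension at most $T$, so $\cK\in{}^{\mathrm p}D^{\ge m-T}$. The complement of $W$ is covered by $s$ relatively affine open sets. By Artin's theorem, the direct image with proper supports of $\cK|_{\cQ_\Theta\setminus W}$ lies in
$$
{}^{\mathrm p}D^{\ge m-T-s}(\Theta)\subset D^{\ge m-T-s-nk}(\Theta)\subset D^{\ge T}(\Theta).
$$
As $\cQ_\Theta\to\Theta$ is proper, restriction to $W$ is injective on $\rH^i$, for $i<T$. Furthermore, $\cK|_W\in{}^{\mathrm p}D^{\ge m-T-s}$, so its cohomology with supports in $\cB\cap W$ vanishes below degree $T/2-s$. Thus
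$$
\rH^i(\cQ_\Theta,\cK)\hookrightarrow\rH^i(W\setminus\cB,\cK)\quad\text{for }i<T/4.
$$
It remains to show that the stalk of $\cK$ at a closed point $z\in W\setminus\cB$ is concentrated in degrees $\ge s/2$.

\medskip\noindent
{\em Step 5.}
Away from $\cB$, the stack $\cC^+$ is open and closed in the stack of all pointed combs. Pass to strict henselizations in Lemma~\ref{lemm:local}. By smooth base change and the K\"unneth formula,
$$
\cK_z=\bigoplus_\Gamma\ \bigotimes_b\rR\Gamma(\Gamma_b,\jmath_!\Lambda).
$$
Here $\Gamma$ runs over the connected components of $\cC^+$ over the henselization at $z$, and the $\Gamma_b$ are the corresponding components for $\cC_b$. If $\Gamma_b$ meets the boundary, its factor lies in degrees $\ge1$. It suffices to prove this for $b=b_j$, whenever $j\le s$ and $x_j\notin V$.

Lemma~\ref{lemm:local} presents each branch of $\cQ\setminus\cB$, in the smooth topology, as a product whose factors generically have no base points. Hence points with two distinct base points form a subset of codimension at least two.

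The component $\Gamma$ dominates a branch of $\cQ$ at $z$. In this branch, take a generic point $z'=(D'\sigma',x')$ of the divisor $\varphi(b_j)=0$. Its only base point is $b_j$, of multiplicity $m_0c$, say. The section $\sigma'$ matches $\Sigma$, has height $h-c$, and is $(\eta h/2)$-free. With $y=\sigma'(b_j)$, smoothness of evaluation gives
$$
m-1=\td z'\le(m-c)-n+\td(x'_j,y).
$$
Thus $\td(x_j',y)\ge n+c-1$, and in particular $c\le n+1$. Since $x'_j\notin V$, Lemma~\ref{lemm:chains} shows that every stable curve of genus zero and degree $c$ through $x'_j$ and $y$ is irreducible and free. The stable limit of a family of sections in $\Gamma$ tending to $z'$ is therefore a comb with a tooth over $b_j$. It lies in $\Gamma$, as required.
\end{proof}

\section{Counting combs}

\subsection*{Betti numbers}

Write $\beta(Y)=\sum_i\dim\rH^i_c(Y,\bF_2)$. This also bounds the Betti numbers of any rank one $\Lambda$-local system with monodromy $\pm1$, since such a system is trivial modulo $2$.

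Let $f:Y'\to Y$ be finite, and $Y_j$ the space of unordered $j$-tuples of distinct points in a fiber. Then
\begin{equation}\label{eqn:koszul}
\beta(Y\setminus f(Y'))\le\sum_{j\ge0}\beta(Y_j).
\end{equation}
Indeed, the Koszul complex with terms $\bigwedge^jf_*\bF_2$ resolves the extension by zero from $Y\setminus f(Y')$, and its $j$-th term is the direct image with proper supports of $\bF_2$ from $Y_j$.

\begin{lemm}\label{lemm:betti}
Let $Y\subset\bA^M$ be defined by $O(M)$ equations of bounded degree. Let $D_1,D_2$ be monic polynomials in $t$ whose coefficients are among the coordinates, and $Y^\circ\subset Y$ the locus where both are squarefree. For large $p$, we have $\beta(Y^\circ)\le C^M$.
\end{lemm}

\begin{proof}
The bound for $Y$ is proved in \cite{WZ} with $\ell$-adic coefficients. We recall the argument, which also applies to finite coefficients. If $f_i$ are the equations, then $\rH_c^*(Y,\overline{\bF}_2)$ is a shift of the cohomology of the Artin--Schreier sheaf of $\sum_iy_if_i$. Consider the Artin--Schreier sheaf of any polynomial of degree $\le d<p$ on $\bA^r$. Its $\rH^i_c$ vanishes for $i<r$. For $i>r$ it is a quotient of $\rH_c^{i-2}$ of a general hyperplane. For $i=r$, Artin's theorem in a pencil shows that it injects into the group for a generic polynomial of degree $d$, which has dimension $(d-1)^r$ by \cite[3.7.2]{Del}. Induction on $r$ gives $\beta(Y)\le C^M$.

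Now apply \eqref{eqn:koszul} to the scheme of multiple roots of $D_1$. This replaces the condition on $D_1$ by an equation $D_1=E^2D'$, with $E$ monic and squarefree, of degree at most $\frac12\deg D_1$. Repeat with $E$, and then do the same for $D_2$. As the degrees are halved at each step, we add $O(M)$ variables and cubic equations in total. We end with $M^{O(\log M)}$ closed varieties, to which the first part applies.
\end{proof}

\subsection*{Weights}

For $\alpha$ and $\Sigma$ invariant under Frobenius, put
$$
z(\alpha,\Sigma)=\sum_{\xi\in\cC(\alpha,\Sigma)(\bF_q)}\frac1{|\operatorname{Aut}\xi|}\prod_v(1-q_v),
$$
where $v$ runs over the closed points of $B$ carrying a tooth of $\xi$, and $q_v=q^{\deg v}$.

\begin{prop}\label{prop:trace}
There are $\delta_1>0$ and $C$ such that, for large $p$, central $\alpha$ of large height $h$, and $\deg\Sigma\le\delta_1h$,
$$
|z(\alpha,\Sigma)|\le C^hq^{(1-\delta_1)h}.
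$$
\end{prop}

\begin{proof}
{\em Step 1.}
Let $z_r$ be the analogous sum over $\bF_{q^r}$. Teeth are points of $\cR$ modulo the affine group, which has $q_v(q_v-1)$ points. Hence $z(\alpha,\Sigma)$ is the sum of
$$
\operatorname{M\ddot ob}(D)\,q^{-\deg D},\qquad D=\prod_cD_c,
$$
over nonexceptional sections $\sigma$ matching $\Sigma$, monic polynomials $D_c$ prime to $|\Sigma|$, and points of $\cR_c$ with values in $\bF_q[t]/D_c$ above $\sigma$, of total class $\alpha$. Up to $(-1)^{\deg D}$, the M\"obius function is the trace function of the sign local system on squarefree polynomials. We bound the Betti numbers of this local system, for each of the $h^{O(1)}$ choices of degrees.

Represent $\sigma$ by a tuple $\varphi$ with first nonzero coefficient $1$. The condition on the class is open and closed, and may be dropped. The pullback of $\cR_c$ to the punctured cone over $\cX|_{B^\circ}$ is the complement of some $\{g_1=\dots=g_l=0\}$ in a fixed affine variety. Replace it by the affine variety $\{\sum u_ig_i=1\}$; this changes the count by a power of $q$. Congruences modulo $D_c$ are expressed by introducing the quotients as variables. So far, we have $O(h)$ variables and equations of bounded degree.

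The condition $\sigma\not\subset V$ is removed by excision. The condition that $\Phi$ has no root is removed by the Koszul complex with coefficients in $\Lambda$. It has boundedly many terms, which are summands of direct images from fiber powers of the scheme of roots. Now pass to $\bF_2$-coefficients. Coprimality of the $\varphi_i$ is removed by excision at infinity, and by \eqref{eqn:koszul} at the finite points, which introduces a squarefree common divisor. The remaining open condition is that $D$, times the polynomial defining the finite part of $|\Sigma|$, is squarefree. By Lemma~\ref{lemm:betti} and the trace formula,
$$
z_r=\sum_\omega n_\omega\,\omega^r,\qquad\sum_\omega|n_\omega|\le C^h.
$$
It suffices to show that the numbers $\omega$ with $n_\omega\ne0$ have weight at most $2(1-\delta_1)h$.

\medskip\noindent
{\em Step 2.}
On combs with $l$ teeth, let $\cP$ be the permutation local system of the teeth. The function $\prod_v(1-q_v)$ is the alternating sum of the traces on the sheaves $\bigwedge^i\cP(-i)$. Consider those combs whose handles lie in a locally closed set $Z$ of nonexceptional sections of height $h'$. We claim that $\rH^*_c$ of these sheaves has weights at most
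\begin{equation}\label{eqn:weight}
2\dim Z+2(h-h')-l/2+O(1).
\end{equation}

For a fixed handle, let $E$ be the stack of teeth attached to it. It is smooth over $B$, with $\kappa=O(1)$ components, by \eqref{eqn:comp}. Let $\operatorname{Conf}\subset E^l$ be the locus of tuples with distinct images in $B$. By smooth base change from $B^l$, the $a$-th direct image of $\Lambda$ under this inclusion is a sum of constant sheaves on the partial diagonals with $l-a$ blocks \cite{Tot}. Among any $i$ indices, at least $i-2a$ are singletons of such a partition, and permuting them acts trivially on the coefficients. The alternating part of $\rH^*(E)^{\otimes j}$ lies in degrees $\ge j-\kappa$. Thus the part of $\rH^*(\operatorname{Conf})$ alternating in $i$ indices lies in degrees at least
$$
\min_a\big(a+\max(0,i-2a-\kappa)\big)\ge(i-\kappa)/2.
$$
The combs with the given handle form an open and closed substack of $[\operatorname{Conf}/\mathfrak S_l]$, of dimension $h-h'-l$. By duality, $\rH^j_c$ of $\bigwedge^i\cP$ on it vanishes for $j>2(h-h'-l)-(i-\kappa)/2$. The Leray spectral sequence over $Z$ and \cite[3.3.4]{Del} give \eqref{eqn:weight}, since $i\le l$.

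\medskip\noindent
{\em Step 3.}
Take a small $\delta$ as in Theorem~\ref{thm:vanish}, and $\epsilon\le\delta/16$. For $l\ge\delta h/2$, Proposition~\ref{prop:dim}(1) bounds \eqref{eqn:weight} by $2h-\delta h/8+O(1)$. For $l<\delta h/2$ and handles that are not $(\eta h/2)$-free, Proposition~\ref{prop:dim}(3) bounds it by $2h-\gamma h+O(1)$.

It remains to treat $\cC^\fr(\alpha,\Sigma)$, where our function is the trace on $\rR\jmath_*\Lambda$. By Theorem~\ref{thm:vanish} and duality,
$$
\rH^j_c(\cC^\fr(\alpha,\Sigma),\rR\jmath_*\Lambda)=0\quad\text{for }j\ge2m-\delta h.
$$
On the open part with $l<\delta h/2$, the group $\rH^j_c$ has weights at most $j+\delta h/2$. The closed complement was treated above. By excision, all weights are at most $2h-\delta h/8+O(1)$.
\end{proof}

\section{Rational points}

\subsection*{Euler products}

For a nonexceptional $\sigma\in X(F)$ and a closed point $v\in B^\circ$, put
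$$
E_v(\sigma;u)=1-\sum_c\frac{\#\cR_{c,\sigma(v)}(\bF_v)}{q_v^{c+1}}\,u^{c\deg v},
$$
where $\cR_{c,y}$ is the fiber over $y$. For other $v$, put $E_v=1$. By the description of teeth above,
\begin{equation}\label{eqn:series}
\sum_{\sigma\notin\mathfrak T\text{ matching }\Sigma}(u/q)^{h(\sigma)}\prod_{v\notin|\Sigma|}E_v(\sigma;u)=\sum_\alpha z(\alpha,\Sigma)\,(u/q)^{h(\alpha)}.
\end{equation}
Let $\phi_c$ be the permutation matrix of Frobenius on the geometric components of $\cR_c$. Put
$$
P(u)=\prod_c\det(1-\phi_cu^c),\qquad P_v(u)=\prod_c\det\big(1-(\phi_cu^c/q)^{\deg v}\big),
$$
so that $P=\prod_{v\in\bA^1}P_v$. Define
$$
G_\sigma(u)=\prod_{v\in\bA^1}\frac{P_v(u)}{E_v(\sigma;u)}=\sum_{i\ge0}g_i(\sigma)u^i.
$$

\begin{lemm}\label{lemm:euler}
There is a $\theta>0$ such that, for large $q$, the series $\log G_\sigma$ converges on $|u|\le q^\theta$, and is $O(1+|h(\sigma)|)$ there.
\end{lemm}

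\begin{proof}
Put $\bar h=1+|h(\sigma)|$. The nonlinear terms in the expansions of the $\log E_v$ contribute $O(1)$. The rest is
$$
\sum_c\sum_{j\ge1}\big(N_{c,j}-\operatorname{tr}\phi_c^j\big)\frac{u^{cj}}j,\qquad N_{c,j}=j\sum_{\deg v=j}\frac{\#\cR_{c,\sigma(v)}(\bF_v)}{q^{(c+1)j}}=O(1).
$$
The variety $\sigma^*\cR_c$ has dimension $c+1$. It is described by boundedly many polynomials of degree $O(\bar h)$ in boundedly many variables, so its Betti numbers are $O(\bar h^C)$ by \cite{Katz}. By \eqref{eqn:comp} and Deligne's theorem,
$$
N_{c,j}-\operatorname{tr}\phi_c^j\ll\min(1,\bar h^Cq^{-j/2})\le\bar h\,q^{-j/2C}.
$$
This suffices, for small $\theta$.
\end{proof}

\subsection*{Components over the ground field}

\begin{lemm}\label{lemm:comp}
If $X(F)\ne\emptyset$, then the space of nonexceptional sections has Frobenius-stable geometric components of arbitrarily large height.
\end{lemm}

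\begin{proof}
At every point of a fiber over $B^\circ$, the tangent directions of immersed free rational curves of bounded degree span the tangent space. This holds in characteristic zero \cite[IV.3.9]{Kol}, hence for large $p$. Attach such curves to an $F$-point, in distinct fibers.

By \cite[Lemmas 2.5 and 2.6]{GHS}, for any $r$, after attaching sufficiently many general ones, we obtain a smooth point of the stack of stable maps whose general deformation is an $r$-free section $\sigma$. Attaching further curves preserves this. By Lang--Weil, we can choose each curve over the residue field of its point of attachment, and add it together with its conjugates. The smooth point is then defined over $\bF_q$, and so is the component through it. Its height tends to infinity with $r$.

We show that $\sigma$ is nonexceptional for large $r$. Being $r$-free and generic, it lies on no proper subvariety with fewer than $r$ parameters. Suppose that it lifts to a section $\sigma'$ of a smooth model of $X_i$. The lift is defined over a separable extension, so all first order deformations of $\sigma$ lift. They generate $\sigma^*T_{\cX/B}$, so $\sigma'$ misses the ramification divisor. By Lemma~\ref{lemm:cover}, $\iota(\sigma')$ has bounded degree. Then $\sigma$ lies on a proper subvariety with $O(1)$ parameters, a contradiction.
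\end{proof}

\subsection*{Picard rank one}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $N_h$ be the number of points of height $h$ in $X(F)\setminus\mathfrak T$. Frobenius-invariant classes of large height $h$ are central, and their number is $h^{O(1)}$. In particular, $N_h\le C^hq^{h+n}$ for large $h$.

\medskip\noindent
{\em Step 1.}
Consider the series
$$
\mathsf Z(u)=P(u)\sum_hN_h\,q^{-h-n}u^h=q^{-n}\sum_{\sigma\notin\mathfrak T}(u/q)^{h(\sigma)}\,G_\sigma(u)\prod_vE_v(\sigma;u).
$$
We bound the contribution of $g_i$ to its coefficient of $u^h$. Fix $0<\delta_2\ll\delta_1$.

Suppose that $i>\delta_2h$. By Lemma~\ref{lemm:euler}, $|g_i(\sigma)|\le C^hq^{-\theta i}$, and the coefficients of $\prod_vE_v=P/G_\sigma$ are at most $C^h$. The contribution is at most $C^hq^{-\theta\delta_2h+O(1)}$.

Suppose that $i\le\delta_2h$. Expanding the Euler product writes $g_i(\sigma)$ as a sum over the $q^i$ monic polynomials $D$ of degree $i$. Each term has absolute value at most one, and depends only on the values of $\sigma$ at the places of $B^\circ$ dividing $D$. Prescribing these values gives at most $(Cq^n)^i$ sets $\Sigma$, with $\deg\Sigma\le i$. For each, $\prod_{v\in|\Sigma|}E_v$ is a fixed polynomial of degree at most $(n+1)i$, with coefficients at most $2^i$. By \eqref{eqn:series} and Proposition~\ref{prop:trace}, the contribution is at most
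$$
C^hq^{(n+1)i-\delta_1h/2}.
$$

Thus there are $h_0$ and $\delta_3>0$, independent of $q$, such that for large $p$
\begin{equation}\label{eqn:decay}
\big|\text{coefficient of $u^h$ in }\mathsf Z\big|\le q^{-\delta_3h},\qquad h\ge h_0.
\end{equation}
The zeros of $P$ are roots of unity. Hence $N_h=\lambda(h)q^h+O(q^{(1-\delta_3/2)h})$, for a quasi-polynomial $\lambda$.

\medskip\noindent
{\em Step 2.}
We show that $\lambda\ne0$. For $h\ge h_0$, let $\nu_h$ be the number of Frobenius-stable geometric components of the space of nonexceptional sections of height $h$. They have dimension $h+n$, and Lang--Weil gives
$$
N_h\,q^{-h-n}=\nu_h+O_h(q^{-1/2}).
$$
Put
$$
\mathsf Z_0(u)=P(u)\sum_{h\ge h_0}N_h\,q^{-h-n}u^h,\qquad\mathsf Y(u)=P(u)\sum_{h\ge h_0}\nu_hu^h.
$$
The coefficients of $\mathsf Z_0$ satisfy \eqref{eqn:decay} in degrees $\ge h_1:=h_0+\deg P$.

Fix a degree $h\ge h_1$, and replace $q$ by $q^r$, for a large prime $r$. This does not change the invariant classes, the polynomial $P$, or the numbers $\nu_{h'}$ with $h'\le h$. Letting $r\to\infty$ in \eqref{eqn:decay}, we see that the coefficient of $u^h$ in $\mathsf Y$ vanishes. So $\mathsf Y$ is a polynomial with integer coefficients, of degree less than $h_1$.

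By Lemma~\ref{lemm:comp}, $\sum_h\nu_h=\infty$. Therefore $\mathsf Y$ has a nonzero Taylor coefficient at $u=1$ in some degree smaller than the order of vanishing of $P$. This coefficient is an integer. On the other hand, $\mathsf Z_0-\mathsf Y$ is uniformly small on $|u|\le2$ when $p$ is large: use Lang--Weil below degree $h_1$, and \eqref{eqn:decay} from there on. The same Taylor coefficient of $\mathsf Z_0$ is thus nonzero. Hence $\mathsf Z_0/P$ has a pole at $u=1$, and $\lambda\ne0$.

\medskip\noindent
{\em Step 3.}
It remains to bound the nonexceptional points of height $h$ on $Y=X\setminus U$. By Proposition~\ref{prop:dim}(3), at most $C^hq^{(1-\gamma)h+O(1)}$ of them are not $\eta h$-free. For the others, take a place $v$ of degree $r=\lfloor\eta h\rfloor$. The reduction of $Y$ has $O_Y(q^{(n-1)r})$ points over $\bF_v$. The $r$-free sections through a given point form an open subset, of dimension $h+n-nr$, of a linear section of the space of sections. By B\'ezout's theorem, their total number is $O_Y(C^hq^{h+n-r})$. For large $p$, both bounds save a power of $q^h$.

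Finally, $\lambda$ is eventually bounded below by a positive constant on some arithmetic progression. This gives the lower bound.
\end{proof}

\subsection*{Del Pezzo surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
For threefolds, apply Theorem~\ref{thm:count}. A del Pezzo surface $X$ has a birational morphism over $F$ to a minimal del Pezzo surface $X'$, which has Picard rank one or is a conic bundle \cite{Isk}. It has an $F$-point, and it suffices to prove density on $X'$.

The exceptional curves of $X$ spread out in bounded families. The contracted locus, and hence $X'$, is thus defined by equations of degrees bounded in terms of $R$. If $X'$ has Picard rank one, Theorem~\ref{thm:count} applies, after increasing $p_0$. Otherwise, $X'$ is a conic bundle over $\bP^1$ with at most seven singular fibers. Over a field of characteristic $\ne2$, such a surface is unirational once it has a rational point \cite[Corollary 8]{KM}.
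\end{proof}

\end{document}
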